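# The stable cohomology of moduli spaces of sheaves on an arbitrary surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rational cohomology ring of the moduli space of stable sheaves of any rank on any smooth complex projective surface, in a range of degrees that tends to infinity with $c_2$. The ring is freely generated by tautological classes. The same holds for modules over an Azumaya algebra. This proves the stabilization conjecture of Coskun and Woolf, read for the stable locus or for intersection cohomology when strictly semistable sheaves exist. We deduce the rational homology form of the Atiyah–Jones conjecture for every projective surface.

## 1. Introduction

Let $X$ be a smooth connected complex projective surface with canonical class $K$. Let $H$ be a very ample divisor and let $\alpha\in\operatorname{Br}(X)$. A *sheaf* is a coherent $\alpha$-twisted sheaf. The results are already new for $\alpha=0$. All cohomology has rational coefficients.

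Fix a locally free sheaf $E_0$ of rank $r\ge2$. Let $M_n$ be the projective moduli space of Gieseker semistable torsion-free sheaves $E$ of rank $r$ with
$$\det E\cong\det E_0,\qquad c_2(E)=c_2(E_0)+n .$$
Let $U_n\subset M_n^\mu\subset M_n^s\subset M_n$ be the open sets of $\mu$-stable vector bundles, $\mu$-stable sheaves and Gieseker stable sheaves.

Suppose $\alpha$ is the class of an unramified order in a division algebra of degree $r$. Then $M_n=M_n^\mu$ is the compactified noncommutative Picard scheme of Hoffmann and Stuhler [HS], with fixed determinant. Hoffmann and Reede [HR] studied the boundary of non-locally-free modules in such compactifications, and showed that it is nowhere dense for del Pezzo orders on $\mathbb P^2$. We show that the boundary of $M_n$ controls its topology, and use this to compute the cohomology.

### Results

For each $k\ge2$ and $a<2k$, place a copy of $H_a(X)$ in degree $2k-a$. Let $R_{\rm gen}$ be the direct sum of these spaces, and let $R$ be the free graded-commutative algebra on $R_{\rm gen}$. A universal sheaf $\mathcal E$ with determinant $\det E_0$ exists on a $\mu_r$-gerbe over $M_n^s$. The slant products $\operatorname{ch}_k(\mathcal E)/\gamma$ define a ring homomorphism
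$$\tau:R\to H^*(M_n^s).$$

**Theorem A.** *Fix $j$. For all sufficiently large $n$, the map $\tau$ is bijective in degrees $\le j$. In these degrees $H^*(M_n^s)=H^*(M_n^\mu)=IH^*(M_n)$.*

**Corollary B.** *Let $\widetilde M^s_n$ be defined like $M_n^s$, with the determinant varying in its $\operatorname{Pic}^0(X)$-coset. Its Betti and Hodge numbers stabilize as $n\to\infty$. The limits are independent of $r$, $c_1$, $H$ and $\alpha$, and equal those of $\operatorname{Pic}^0(X)\times X^{[n]}$. The limiting Poincaré series is*
$$(1-t^2)\prod_{m\ge1}\frac{(1+t^{2m-1})^{2b_1(X)}}{(1-t^{2m})^{b_2(X)+2}} .$$

For $\alpha=0$ this is the conjecture of Coskun and Woolf [CW], with the stable locus in place of the full moduli space when the two differ.

**Theorem C.** *Fix $j$. For all sufficiently large $n$, the ring $H^*(U_n)$ agrees in degrees $\le j$ with the free graded-commutative algebra on the classes $c_k(\mathcal E)/\gamma$ of positive degree with $2\le k\le r$.*

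Take $\alpha=0$ and $E_0$ trivial. By Donaldson's theorem, $U_n$ is the moduli space of irreducible $SU(r)$-instantons of charge $n$ for a Kähler metric in the class $H$. The same classes freely generate the rational cohomology of the space of all irreducible connections modulo gauge, by the standard calculation in [AB, §2] and [DK, §5.1]. So the inclusion of the instantons in that space is a rational homology isomorphism in a range tending to infinity. This is the rational form of the Atiyah–Jones conjecture [AJ] for $X$.

We do not obtain an effective range or integral coefficients, and we do not treat ramified orders. We make no claim about the ordinary cohomology of $M_n$ when $M_n\ne M_n^s$.

### Previous results

Rank one is due to Göttsche and Göttsche–Soergel [Gö, GS]. In higher rank on an arbitrary surface, the best results known to me are:

- irreducibility for large $c_2$, by Gieseker–Li [GL] and O'Grady [OG], with a twisted version by Lieblich [Lb];
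- the computation of $b_1$ and $b_2$ in rank two, by J. Li [Li2];
- Taubes's description of the direct limit of the instanton moduli spaces [Ta], which does not give stabilization at a finite stage.

Results in all degrees required special surfaces. They include K3 and abelian surfaces (see [Y1, Y2]), rational surfaces with $K\cdot H<0$ [CW, Ma], and tautological generation on Poisson surfaces [Mk]. Piskunov [Pi] recently treated the first two Betti numbers on bielliptic surfaces. The Atiyah–Jones conjecture is known integrally for $SU(2)$ on $S^4$, on ruled surfaces and on rational surfaces [BHMM, HM, Ga].

### Method

Let $T_n$ parametrize inclusions $E\subset E'$ of colength one. The main step is a Lefschetz theorem for the boundary: a class of low degree that vanishes on $T_n$ is zero (§5). In §6 we compute the cohomology of $T_n$ from that of the $(n-1)$-st moduli space. Together these show that the non-tautological classes of lowest degree inject from level $n$ to level $n-1$. In §8 we show that such a class cannot persist for all $n$.

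In degree zero this is the strategy of Gieseker–Li and O'Grady. The idea of pushing cycles into the boundary is Li's [Li2]. We reach all degrees by combining Deligne's theory of weights with a vanishing theorem for Quot schemes of curves.

## 2. Preliminaries

### Sheaves

We regard twisted sheaves as sheaves of weight one on a $\mu_d$-gerbe representing $\alpha$. They then have Chern classes in $H^*(X)$. On a curve we remove the twist by tensoring with a twisted line bundle.

Let $\mathcal M_n=\mathcal M_n^\lambda$ be the stack of torsion-free sheaves $E$ of rank $r$, equipped with an isomorphism $\det E\cong\det E_0$, such that
$$c_2(E)=c_2(E_0)+n,\qquad \mu_{\max}(E)-\mu_{\min}(E)\le\lambda .$$
We always take $\lambda$ so large that $E_0\in\mathcal M_0$. The slope condition is unaffected by changing $E$ at finitely many points.

We use the following standard facts. See [HL], and [Si, Lb, Y2] for the twisted case.

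**(S1)** $\mathcal M_n$ is the quotient of a quasi-projective scheme by a general linear group. Its stable part is a $\mu_r$-gerbe over $M_n^s$.

**(S2)** Tensor products, modulo torsion, preserve $\mu$-semistability, and Bogomolov's inequality holds. In the twisted case, pull back to a finite cover that kills $\alpha$. By the Le Potier–Simpson estimate, $\dim\operatorname{Hom}(F,F')$ for torsion-free $F,F'$ is bounded in terms of the ranks and an upper bound for $\mu_{\max}(F')-\mu_{\min}(F)$.

**(S3)** Put $d_n=\chi(\mathcal O_X)-\chi(E,E)=d_0+2rn$. Let $o(E)$ be the dimension of the space of traceless maps $E\to E\otimes K$. Locally near $E$, the stack $\mathcal M_n$ is cut out by $o(E)$ equations in a smooth stack of dimension $d_n+o(E)$.

**(S4)** The Quot scheme of length $\ell$ quotients of a rank $r$ bundle on $X$ has dimension $(r+1)\ell$. The locus $\mathcal M_{n,\ell}$ where $E^{\vee\vee}/E$ has length $\ell$ is locally closed. Up to nilpotents, it is the relative Quot scheme over $\mathcal M_{n-\ell,0}$. In an irreducible family, the locus of non-locally-free members is empty or has codimension at most $r-1$. See [HL, Theorem 6.A.1 and Chapter 9].

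**(S5)** Let $\alpha=0$. Families of $\mu$-semistable sheaves with fixed determinant and Chern classes map naturally to a projective scheme, Li's Donaldson–Uhlenbeck space. An ample class pulls back to a positive multiple of
$$\theta=c_2(\mathcal E)/[H].$$
If two sheaves have the same image, the double duals of their $\mu$-Jordan–Hölder graded sheaves are isomorphic. See [Li1] and [HL, §8.2].

A *family* over a reduced scheme $B$ is a flat family $\mathcal E$ of sheaves in $\mathcal M_n$ with $\det\mathcal E\cong N\boxtimes\det E_0$ for some line bundle $N$ on $B$. It defines a map to $\mathcal M_n$ from the gerbe of $r$-th roots of $N$, which has the same rational cohomology as $B$. Thus $\xi\in H^*(\mathcal M_n)$ gives a class $\xi(\mathcal E)\in H^*(B)$. This class is unchanged when $\mathcal E$ is tensored with a line bundle from $B$.

### Topology

Cohomology, Borel–Moore homology and mixed Hodge structures of quotient stacks are defined by the usual finite-dimensional approximations.

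**(T1)** Suppose $Z$ is locally cut out by $k$ equations in a smooth space of dimension $d+k$. Then $\mathbb Q_Z[d]\in{}^pD^{\ge0}$ [BBD, §4.1]. Hence:

- if $Z$ is an affine variety, then $H^i_c(Z)=0$ for $i<d$;
- removing a closed subset of dimension at most $d-i-2$ does not change $H^i(Z)$.

**(T2)** If $B'\to B$ is a surjection of projective schemes, the kernel of $H^j(B)\to H^j(B')$ has weights $<j$ [De, 8.2.5]. Suppose a class in $H^j(B)$ lies in the image of a pure Hodge structure of weight $j$. By strictness, it vanishes if its pullback to $B'$ does.

**(T3)** If $f:P\to B$ is projective and surjective and $B$ is smooth, then $\mathbb Q_B\to Rf_*\mathbb Q_P$ has a retraction. It is given by the normalized trace of a resolved multisection.

### Two estimates

**Lemma 2.1.** *Fix $\lambda$. The numbers $o(E)$ are bounded independently of $n$, and $\mathcal M_n$ is empty for $n\ll0$. For some $\varepsilon>0$, the sheaves in $\mathcal M_n$ that are not $\mu$-stable form a locus of dimension at most $d_n-\varepsilon n+O(1)$.*

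*Proof.* The first claim follows from (S2). Put $\nu=c_1/\operatorname{rk}$ and $\delta=\nu^2/2-\operatorname{ch}_2/\operatorname{rk}$. For an extension $0\to E_1\to E\to E_2\to0$ of torsion-free sheaves, put $\eta=\nu_2-\nu_1$. Then
$$r\delta=r_1\delta_1+r_2\delta_2-\frac{r_1r_2}{2r}\eta^2,$$
$$\chi(E_1,E_2)=r_1r_2\Big(\chi(\mathcal O_X)+\tfrac12\eta(\eta-K)-\delta_1-\delta_2\Big).$$
When $\eta\cdot H$ is bounded, the Hodge index theorem gives $\eta^2\le O(1)$ and $\frac12\eta(\eta-K)\le\frac14\eta^2+O(1)$. By the first formula and Bogomolov's inequality, $\delta$ is bounded below on sheaves of rank $\le r$ with $\mu_{\max}-\mu_{\min}\le\lambda$. Since $r\delta=n+O(1)$ on $\mathcal M_n$, the second claim follows.

If $E$ is not $\mu$-stable, let $E_1$ be the first step of a $\mu$-Jordan–Hölder refinement of its Harder–Narasimhan filtration. Each of $\delta_1,\delta_2,-\eta^2$ is bounded below. The two formulas therefore give $\chi(E_1,E_2)\le-\varepsilon n+O(1)$.

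By (S2), all groups $\operatorname{Hom}$ and $\operatorname{Ext}^2$ among $E_1,E_2$ have bounded dimension. So the stack of these extensions has dimension at most
$$-\chi(E_1,E_1)-\chi(E_2,E_2)-\chi(E_2,E_1)+O(1)=d_n+\chi(E_1,E_2)+O(1).\qquad\square$$

By (S3) and (T1), for fixed $j,\lambda$ and $n\gg0$ we obtain
$$H^j(\mathcal M_n^\lambda)=H^j(M_n^s)=H^j(M_n^\mu),\qquad H^j(\mathcal M^\lambda_{n,0})=H^j(U_n).\tag{2.1}$$

**Lemma 2.2.** *Fix $c$ and $N$, and let $n\gg0$. Let $\Sigma\subset M_n$ be irreducible and closed, with $\dim\Sigma\ge d_n-c$. Then a general $N$-dimensional linear section $Y$ of $\Sigma$ lies in $M_n^\mu$, and $\theta$ is ample on $Y$.*

*Proof.* The first claim follows from Lemma 2.1.

Choose a $\mu$-stable twisted bundle $V$, for instance one of minimal rank. Applying (S5) to the untwisted sheaves $E\otimes V^\vee$ gives a morphism $\phi$ from $M_n^\mu$ to a projective scheme. It pulls an ample class back to a positive multiple of $\theta$.

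The point $\phi(E)$ determines the double duals of the $\mu$-Jordan–Hölder factors of $E\otimes V^\vee\otimes V$, and $E$ is a direct summand of this sheaf. So only finitely many double duals $E^{\vee\vee}$ occur in a fibre of $\phi$. By (S4) and Lemma 2.1, the fibres have dimension at most $(r+1)n+O(1)$.

Hence the pairs of distinct points of $\Sigma\cap M_n^\mu$ in a common fibre form a set of dimension at most
$$\dim\Sigma+(r+1)n+O(1)<2(\dim\Sigma-N).$$
Here we used $r\ge2$. Two distinct points impose two conditions on each hyperplane, so $Y$ contains no such pair. Thus $\phi|_Y$ is finite. $\square$

## 3. Modifications along a curve

The next lemma is in the spirit of the connectedness theorems of Fulton and Lazarsfeld [FL].

**Lemma 3.1.** *Let $C$ be a smooth projective curve of genus $g$, let $x\in C$, and let $W$ be a coherent sheaf of rank $r$ on $C$. Let $Q$ be the Quot scheme of subsheaves $A\subset W$ of rank one and degree $e$. Let $Q^\circ\subset Q$ be the open set where $W/A$ is locally free at $x$. Put*
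$$a=\deg W-re-(r-1)(g-1).$$

1. *$H^i_c(Q^\circ)=0$ for $i\le a-r$.*
2. *If $W$ is locally free, every component of $Q$ has dimension at least $a$, and every complete subvariety of $Q^\circ$ has dimension less than $r$.*

*Proof.* Suppose first that $W$ is locally free. The lower bound in (2) is the usual one, because $a=\chi(A,W/A)$.

Choose a line bundle $L$ with $b=\deg L-e\ge2g$ and an embedding $W\subset L^{\oplus r}$ that is an isomorphism at $x$. A point of $Q$ is a line bundle $A$ with a nonzero map $(s_1,\dots,s_r):A\to L^{\oplus r}$ whose composite to $L^{\oplus r}/W$ vanishes. It lies in $Q^\circ$ exactly when some $s_k(x)\neq0$.

The maps $A\to L^{\oplus r}$ with $s_k(x)\ne0$ form a vector bundle of rank $(r-1)(b+1-g)$ over $\operatorname{Sym}^b(C\setminus x)$, via the divisor of $s_k$. This is a smooth affine variety. So evaluation at $x$ is an affine morphism $Q^\circ\to\mathbb P^{r-1}$, which proves (2).

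Stratify $Q^\circ$ by the first index $k$ with $s_k(x)\ne0$. In the affine variety just described, the stratum is locally cut out by $r\deg L-\deg W+k-1$ equations. Its expected dimension is $a-k+1$. Now (1) follows from (T1).

In general write $W=W_0\oplus T$, with $W_0$ locally free and $T$ of finite length $\ell$. Stratify $Q^\circ$ by the length $t$ of $T'=A\cap T$. The pairs $(T',A)$ form a scheme that is proper and bijective over the stratum, hence homeomorphic to it. Project this scheme to the Quot scheme parametrizing $T'\subset T$.

The fibre over $T'$ is empty unless $T/T'$ vanishes at $x$. In that case it is a vector bundle of rank $\ell-t$ over the space $Q^\circ$ for $(W_0,e-t)$. Its compactly supported cohomology therefore vanishes in degrees at most
$$(a-\ell+rt)-r+2(\ell-t),$$
which is at least $a-r$. The Leray spectral sequence proves (1). $\square$

Now let $C\in|mH|$ be smooth of genus $g\ge2$, and fix $x\in C$. The degree $D$ of $E|_C$ is the same for all our sheaves. Put
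$$f=\Big\lfloor\frac Dr+\frac{r-2}{r-1}\,g\Big\rfloor,\qquad a(C)=\frac g{r-1}-(r-1)(K\cdot C+1).$$
Since $g$ is quadratic in $m$ and $K\cdot C$ is linear, $a(C)$ can be made arbitrarily large.

**Lemma 3.2.**

1. *The class $\theta^{r^2g}$ vanishes on the open subset of $M_n^\mu$ where $E|_C$ is a stable vector bundle.*
2. *If $E|_C$ is a vector bundle but is not stable, it has a line bundle quotient of degree $\le f$. It also has a rank one quotient of degree exactly $f$.*
3. *Let $\lambda\ge2C\cdot H$, let $E\in M_n^\mu$, and let $F$ be a rank one quotient of $E|_C$ of degree $\le f$. Put $G=\ker(E\to F)$, and form $Q$ with $W=G|_C$ and $e=\deg F-C^2$. For $A\in Q$, define $E_A$ by letting $E_A(-C)\subset G$ be the preimage of $A$. Then $a\ge a(C)$ and all $E_A$ lie in $\mathcal M_n$. The point $A=E(-C)/G(-C)$ gives $E_A=E$. If $A\notin Q^\circ$, then $E_A$ is not locally free.*

*Proof.* (1) On this open set, $2rm\theta=c_2(\mathcal End\,\mathcal E)/[C]$ is pulled back from the moduli space of stable bundles on $C$. That space has dimension less than $r^2g$.

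(2) There is a quotient bundle of some rank $l<r$ and slope $\le D/r$. By Mukai–Sakai [MS], a bundle of rank $l$ and slope $\mu$ has a line bundle quotient of degree at most $\mu+(l-1)g/l$. This gives degree $\le f$. Shrinking the kernel raises the degree to $f$.

(3) We have $\deg W=D-C^2$ and $C^2=2g-2-K\cdot C$. Hence
$$a=D-r\deg F+(r-1)(C^2-g+1)\ge a(C).$$
The sheaves $E_A/G=A(C)$ and $E/G=F$ have the same rank and degree on $C$. So $E_A$ and $E$ have the same determinant and $c_2$. The inclusions $E(-C)\subset E_A\subset E(C)$ give the slope bound.

If $W/A$ has torsion at $x$, then $E_A(-C)$ has positive finite colength in another subsheaf of $G$. It is therefore not locally free. $\square$

## 4. Smoothness in high codimension

For semistable untwisted sheaves, the next proposition is due to Gieseker–Li and O'Grady. We adapt their argument to our stacks.

**Proposition 4.1.** *Fix $c\ge0$ and $\lambda$. For $n\gg0$, the locus $\{o(E)>0\}\subset\mathcal M_n$ has dimension less than $d_n-c$.*

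*Proof.* Let $o_0$ bound $o(E)$ on $\mu$-stable sheaves. Choose $C$ with $a(C)\ge c+o_0+r$. We may enlarge $\lambda$ so that $\lambda\ge2C\cdot H$.

*Step 1. For $n\gg0$, every irreducible closed $\Sigma\subset\mathcal M_n$ of dimension $\ge d_n-c$ contains a non-locally-free sheaf.*

The general member of $\Sigma$ is $\mu$-stable. By Lemma 2.2 with $N=r^2g$ and Lemma 3.2(1), $\Sigma$ contains a $\mu$-stable $E$ such that $E|_C$ is not a stable bundle. We may assume $E$ is locally free.

Apply Lemma 3.2(3) with $F$ a line bundle, so that $G$ is locally free. By (S3), the closed set $\{A\in Q:E_A\in\Sigma\}$ has dimension at least
$$a+\dim\Sigma-(d_n+o(E))\ge r$$
at the point giving $E$. By Lemma 3.1(2) it is not contained in $Q^\circ$. This proves Step 1.

*Step 2.* Call a triple $(n,k,e)$ with $k\ge1$ and $e\ge-c$ *bad* if $\{o\ge k\}\subset\mathcal M_n$ has a component $\Sigma$ of dimension $\ge d_n+e$. By Lemma 2.1 and (S3), $k$ and $e$ are bounded on bad triples.

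Let $(n,k,e)$ be bad, with $n$ large. By Step 1 and (S4), for some $\ell\ge1$ there is an irreducible locally closed subset of $\Sigma\cap\mathcal M_{n,\ell}$ of dimension at least $d_n+e-(r-1)$. Its set $\Sigma'$ of double duals satisfies
$$\dim\Sigma'\ge d_{n-\ell}+e+(r-1)(\ell-1).$$
In particular $\ell$ is bounded. Also $o(E^{\vee\vee})\ge o(E)$, since maps extend to double duals.

If $\dim\Sigma'>d_{n-\ell}+e$, then $(n-\ell,k,e+1)$ is bad.

Otherwise $\ell=1$ and the general fibre over $\Sigma'$ has dimension $r+1$. Then every colength one subsheaf of a general $E'\in\Sigma'$ lies in $\Sigma$. A nonzero traceless map $E'\to E'\otimes K$ does not preserve a general such subsheaf. So $o(E')\ge k+1$, and $(n-1,k+1,e)$ is bad.

In both cases $k+e$ increases while $n$ drops by a bounded amount. This can happen only a bounded number of times, so there is no bad triple with $n\gg0$. $\square$

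**Corollary 4.2.** *Fix $\lambda$ and $N>j$, and let $n\gg0$. A general $N$-dimensional linear section $Y\subset M_n$ is smooth and lies in $M_n^\mu$. The class $\theta$ is ample on $Y$, and*
$$H^j(\mathcal M_n)\cong H^j(Y)\cong IH^j(M_n).$$
*In particular $H^j(\mathcal M_n)$ is pure of weight $j$.*

*Proof.* Let $M^\circ\subset M_n^\mu$ be the smooth open set where $o=0$. By (S3), Lemma 2.1 and Proposition 4.1, it is dense of pure dimension $d_n$. The codimension of its complement tends to infinity. Hence $Y\subset M^\circ$ and $H^j(\mathcal M_n)=H^j(M^\circ)=IH^j(M_n)$.

Now apply Lemma 2.2 and the Lefschetz theorem for general linear sections of smooth quasi-projective varieties [GM, II.1.2]. $\square$

There is a Brauer–Severi scheme $\widetilde Y\to Y$ that carries a universal family. Pullback to $\widetilde Y$ is injective on cohomology.

## 5. A Lefschetz theorem for the boundary

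Let $T_n$ be the stack of colength one inclusions $E\subset E'$ with $E\in\mathcal M_n$ and $E'\in\mathcal M_{n-1}$. The projection $T_n\to\mathcal M_n$ is projective, and its image is the non-locally-free locus.

**Theorem 5.1.** *Fix $j$ and a sufficiently large $\lambda$. For $n\gg0$, the map $H^j(\mathcal M_n)\to H^j(T_n)$ is injective.*

*Proof.* Choose $C$ with $a(C)\ge j+r$, and assume $\lambda\ge2C\cdot H$. Take $Y$ as in Corollary 4.2, with $N=j+r^2g$. Let $\xi$ lie in the kernel. Purity and (T2) give:

$(*)$ *The class $\xi$ vanishes on every family of non-locally-free sheaves in $\mathcal M_n$ over a projective base.*

Let $Z_1\subset\widetilde Y$ be the non-locally-free locus. By $(*)$, $\xi$ vanishes on $Z_1$. Let $Z_2\to\widetilde Y$ be the relative Quot scheme of rank one quotients of $E|_C$ of degree $f$. We claim that $\xi$ also vanishes on $Z_2$.

Carry out the construction of Lemma 3.2(3) over $Z_2$. The sheaves $G$ form a flat family of torsion-free sheaves, so the sheaves $G|_C$ are flat too. We obtain a projective relative Quot scheme $P\to Z_2$, a family $(E_A)$ over $P$, and a section of $P\to Z_2$ along which this is the original family.

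Let $P^\circ\subset P$ be the open set with fibres $Q^\circ$. Lemma 3.1(1) and the Leray spectral sequence give $H^j_c(P^\circ)=0$. Hence
$$H^j(P)\to H^j(P\setminus P^\circ)$$
is injective. The sheaves over the projective scheme $P\setminus P^\circ$ are not locally free. By $(*)$, $\xi$ vanishes there, so it vanishes on $P$. Restricting to the section proves the claim.

Let $Z\subset Y$ be the closed set where $E|_C$ is not a stable vector bundle. By Lemma 3.2(2), $Z$ lies in the image of $Z_1\sqcup Z_2$. By (T2), $\xi|_Z=0$, so $\xi|_Y$ comes from $H^j_c(Y\setminus Z)$.

Lemma 3.2(1) now gives $\theta^{N-j}\,\xi|_Y=0$. By the hard Lefschetz theorem $\xi|_Y=0$, and so $\xi=0$. $\square$

## 6. Modifications at a point

The next lemma is a form of dimensional reduction. Its use here is a topological analogue of the projectivization formula of Jiang and Leung [JL]. We write $H^*(B,P)$ for the relative cohomology of a map $P\to B$.

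**Lemma 6.1.** *Let $\phi:V_0\to V_1$ be a map of vector bundles of ranks $n_0,n_1$ on a quotient stack $B$. Let $P^+\subset V_0$ and $P^-\subset V_1^\vee$ be the spaces of nonzero vectors in the fibrewise kernels of $\phi$ and $\phi^\vee$. Then*
$$H^i(B,P^+)\cong H^{i-2(n_0-n_1)}(B,P^-).$$
*If $J^\pm=\ker(H^*(B)\to H^*(P^\pm))$, then $c_{n_1}(V_1)J^+=c_{n_0}(V_0)J^-$.*

*Proof.* Let $N^\pm$ be the kernels including the zero section, and write $\pi$ for every projection to $B$. Since $N^\pm$ are cones, $H^*(B,P^\pm)=H^*(B,R\pi_!\mathbb Q_{N^\pm})$ [KS, 3.7.5]. Consider the closed set
$$\Omega=\{(v,w)\in V_0\oplus V_1^\vee:\operatorname{Re}\langle\phi v,w\rangle\le0\}.$$
The fibre of $\Omega\to V_0$ is the whole vector space over points of $N^+$. Elsewhere it is a closed half-space, which has no compactly supported cohomology. The same applies to the other projection. Restriction therefore gives
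$$R\pi_!\mathbb Q_{N^+}[-2n_1]\cong R\pi_!\mathbb Q_\Omega\cong R\pi_!\mathbb Q_{N^-}[-2n_0].$$
This proves the first claim. For the second, compute in both ways the image of restriction to the zero section, $H^*(B,R\pi_!\mathbb Q_\Omega)\to H^*(B)$. $\square$

Let $\mathcal S$ be the stack of sheaves of length one. It is a $\mathbb G_m$-gerbe over $X$, and $H^*(\mathcal S)=H^*(X)[h]$, where $h$ is the first Chern class of the tautological line.

Let $\operatorname{Quot}_n$ parametrize subsheaves of $E_0$ of colength $n$. In this section $\mathcal N_n$ denotes either $\mathcal M_n$ or $\operatorname{Quot}_n$, and $T_n$ denotes the corresponding space of inclusions $E\subset E'$. In both cases we have $\tau:R\to H^*(\mathcal N_n)$ and two maps
$$p=(E',E'/E):T_n\to\mathcal N_{n-1}\times\mathcal S,\qquad q=(E,E'/E):T_n\to\mathcal N_n\times\mathcal S .$$

On $\mathcal N_n\times\mathcal S$, the complex $R\operatorname{Hom}(E,S)$ is represented by a map $V_0\to V_1$ with $n_0-n_1=r$. The two kernels in Lemma 6.1 are $\operatorname{Hom}(E,S)$ and $\operatorname{Ext}^1(S\otimes K^{-1},E)$. A nonsplit extension of a length one sheaf by $E$ is torsion-free and lies in $E^{\vee\vee}$. Thus $P^+=T_{n+1}$ and $P^-=T_n$, and
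$$H^i(\mathcal N_n\times\mathcal S,\,T_{n+1})\cong H^{i-2r}(\mathcal N_n\times\mathcal S,\,T_n).\tag{6.1}$$
The left side refers to $p$ and the right side to $q$.

Let $\beta:R_{\rm gen}\to H^{>0}(\mathcal S)$ be given by the slant products of the Chern character of the universal length one sheaf. By Grothendieck–Riemann–Roch, it sends the generator $(k,\gamma)$ to
$$\pm\,h^{k-2}\operatorname{PD}(\gamma)/(k-2)!+(\text{lower powers of }h).$$
So $\beta$ is injective.

Let $\sigma$ be the $H^*(\mathcal S)$-algebra automorphism of $R\otimes H^*(\mathcal S)$ with $\sigma(u)=u-\beta(u)$ for $u\in R_{\rm gen}$. Additivity of the Chern character gives
$$q^*(\tau\otimes1)=p^*(\tau\otimes1)\,\sigma.\tag{6.2}$$

**Proposition 6.2.** *Suppose $\tau:R\to H^*(\mathcal N_n)$ is bijective in degrees $<j$ for $n\gg0$. Then, for $n\gg0$:*

1. *$p^*$ is bijective in degrees $\le j$;*
2. *$\tau$ is injective in degree $j$.*

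*Proof.* (1) Let $\mathsf P(m)$ be the statement that the relative cohomology of $p$ vanishes in degrees $\le m$ for $n\gg0$. Equivalently, $p^*$ is bijective below degree $m$ and injective in degree $m$. The statement $\mathsf P(-1)$ is trivial.

Suppose $\mathsf P(m)$ holds with $m<j$. By (6.2) and the hypothesis, $q$ has the same property. Then (6.1) gives $\mathsf P(m+2r)$. Iterating, we reach $\mathsf P(j-1)$ and then $\mathsf P(j+1)$.

(2) This is clear for $j=0$. Let $j>0$, and suppose $0\ne t\in R^j$ and $\tau(t)=0$. By (1) and (6.2), $(\tau\otimes1)(\sigma t)=0$. The difference $\sigma t-t$ lies in $R^{<j}\otimes H^{>0}(\mathcal S)$, where $\tau\otimes1$ is injective. Comparing Künneth components gives $\sigma t=t$.

Write $t$ as a polynomial in a homogeneous basis $(u_i)$ of $R_{\rm gen}$. Let $t_s$ be its part of highest polynomial degree $s\ge1$. The part of $\sigma t-t$ of polynomial degree $s-1$ is
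$$\sum_i\pm\,\frac{\partial t_s}{\partial u_i}\otimes\beta(u_i).$$
The $\beta(u_i)$ are linearly independent, so all partial derivatives of $t_s$ vanish. This is a contradiction. $\square$

## 7. Quot schemes of points

For $k\ge0$ put $m_k=\lfloor k/r\rfloor+1$. Let $F_m$ be the punctual Quot scheme of length $m$ quotients of $\mathcal O^{\oplus r}$ at a point $x$ of a smooth surface. Its Poincaré polynomial is given by
$$\sum_m P(F_m;t)\,z^m=\prod_{k\ge0}(1-t^{2k}z^{m_k})^{-1}.\tag{7.1}$$
See [NY, Corollary 3.10] and [Mo].

Let $\mathsf K=\bigoplus_\ell\mathsf K_\ell$ be the free graded-commutative algebra generated by one copy of $H^a(X)$ for each $k\ge0$ and each $a$. This copy has degree $2k+a$ and length $\ell=m_k$.

**Proposition 7.1.** *Let $\mathcal Q\to B$ be the relative Quot scheme of length $\ell$ quotients of a family of rank $r$ bundles on $X$. Then*
$$\dim H^i_c(\mathcal Q)\le\dim\,(H_c^*(B)\otimes\mathsf K_\ell)^i .$$

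*Proof.* Let $\kappa_k\in H^{2k}(F_m)$ be the class $\operatorname{ch}_k$ of the tautological rank $m$ bundle of quotients.

*Step 1. The class $\kappa_k$ is nonzero on $F_{m_k}$.*

This is clear for $k=0$. Let $T_m^x\subset F_m\times F_{m-1}$ be the nested punctual Quot scheme. Apply Lemma 6.1 to $R\operatorname{Hom}(E,S)$ on $F_m\times B\mathbb G_m$, with $S$ supported at $x$. Then $P^+=T^x_{m+1}$ and $P^-=T^x_m$.

The bundles $V_0,V_1$ are pulled back from $F_m$ and tensored with the tautological line. The two bundles on $F_m$ have equal rational Chern classes. Indeed, the Chern character of the derived restriction of the universal subsheaf to $F_m\times\{y\}$ does not depend on $y$, and it equals $r$ for $y\ne x$.

Hence $c_{n_0}(V_0)=h^rc_{n_1}(V_1)$. The class $c_{n_1}(V_1)$ is monic in $h$, so it is not a zero divisor, and $J^+=h^rJ^-$. Starting from $T_1^x=\mathbb P^{r-1}$, we find that $h^k\ne0$ on $T_m^x$ for $k<rm$.

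Now take $k\ge1$ and $m=m_k$. By (7.1), $H^{2k}(F_{m-1})=0$. So $\kappa_k$ pulls back to $h^k/k!\ne0$ on $T^x_m$.

Choose $z_k\in H_{2k}(F_{m_k})$ with $\langle\kappa_k,z_k\rangle=1$. Changes of local coordinates and trivializations act on $F_{m_k}$ through a connected group, so they preserve $z_k$.

*Step 2. The higher direct images of the support map $\pi:\mathcal Q\to B\times\operatorname{Sym}^\ell X$.*

For a sequence $s=(s_k)_{k\ge0}$ of nonnegative integers with $\sum m_ks_k=\ell$, put $|s|=\sum ks_k$ and define
$$\nu_s:B\times\prod_k\operatorname{Sym}^{s_k}X\to B\times\operatorname{Sym}^\ell X,\qquad (b,(Z_k))\mapsto\Big(b,\sum m_kZ_k\Big).$$
Pull $\pi$ back to $B\times\prod_kX^{s_k}$. Over the open set of distinct points it is a fibre bundle with fibre $\prod_kF_{m_k}^{s_k}$. There, evaluation on $\prod_k z_k^{\times s_k}$ maps the pullback of $R^{2|s|}\pi_*\mathbb Q$ to $\mathbb Q$.

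This map extends uniquely over the diagonals, because the constant sheaf is the direct image of its restriction to the open set. By adjunction and symmetry we obtain
$$\Phi:R^i\pi_*\mathbb Q\to\bigoplus_{2|s|=i}\nu_{s*}\mathbb Q .$$
We claim that $\Phi$ is an isomorphism. By (7.1), the stalks on both sides have the same dimension.

Consider first a stalk at $(b,\ell y)$. The target has a basis indexed by the sequences $s$. Each $s$ is determined by the partition having $s_k$ parts equal to $k$ for $k\ge1$. For any such sequence $s'$, the monomial $\prod_{k\ge1}\kappa_k^{s'_k}$ extends to the preimage of a neighbourhood of $(b,\ell y)$.

We evaluate it on $\prod z_k^{\times s_k}$ in a nearby fibre, where $\kappa_k$ is the sum of the classes $\kappa_k$ of the factors. The result is zero unless the partition of $s'$ refines that of $s$. If $s'=s$, it equals $\prod_{k\ge1}s_k!$. This matrix is triangular and invertible, so $\Phi$ is surjective on the stalk.

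Near a point $(b,\sum\ell_iy_i)$ with distinct $y_i$, the tautological bundle splits according to the $y_i$. The same computation gives a tensor product of such matrices. This proves the claim, and the Leray spectral sequence gives the inequality. $\square$

**Corollary 7.2.** *Fix $j$. For $n\gg0$, the map $\tau:R^j\to H^j(\operatorname{Quot}_n)$ is bijective.*

*Proof.* The algebra $\mathsf K$ has one generator of degree zero, and it has length one. Its other generators match those of $R$ in degree, under $(k,H^a(X))\leftrightarrow(k+2,H_{4-a}(X))$. Thus
$$\dim H^j(\operatorname{Quot}_n)\le\dim\mathsf K_n^j\le\dim R^j.$$
Now use Proposition 6.2(2) and induction on $j$. $\square$

## 8. Proof of Theorem A

### A Bertini lemma

**Lemma 8.1.** *Fix $c$ and a family $(E_b)_{b\in B}$ over a variety. For $m\gg0$ and all $b$, the maps $\phi\in\operatorname{Hom}(E_0(-m),E_b)$ for which $\det\phi$ does not define an integral curve form a set of codimension at least $c$. The same holds for sections of $\mathcal O_X(m)$.*

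*Proof.* The argument also works in rank one, which gives the last sentence. For $y\in X$, let $u$ be the germ of $\det\phi$ and put
$$t_y(\phi)=\dim\mathcal O_y/(u,\partial_1u,\partial_2u).$$
Suppose the divisor $\Gamma\in|rmH|$ of $\det\phi$ is reduced and decomposes as $\Gamma_1+\Gamma_2$, with $0<\Gamma\cdot\Gamma_1\le\Gamma\cdot\Gamma_2$. The Hodge index theorem gives
$$\sum_yt_y(\phi)\ge\Gamma_1\cdot\Gamma_2\ge\tfrac12\Gamma\cdot\Gamma_1\ge rm/2 .$$
If $\Gamma$ is nonreduced or $\det\phi=0$, the sum is infinite. So it suffices to bound $\sum t_y(\phi)$ independently of $m$, outside a set of codimension $c$.

Put $L=\mathcal Hom(E_0,E_b)_y$. The condition $t_y\ge k$ is a closed condition on the image of $\phi$ in $L/\mathfrak m_y^{k+1}L$. Its codimension $c_k(b,y)$ is nondecreasing in $k$.

Suppose this codimension were bounded. Then it would be eventually constant, and one irreducible component would persist for all $k$. So $t_y=\infty$ on some coset $\phi+\mathfrak m_y^{k+1}L$. Take $\psi$ general in a finite-dimensional space generating $\mathfrak m_y^{k+1}L$. By Bertini's theorem, $\phi+\psi$ is transverse to the rank stratification on a punctured neighbourhood of $y$. Then $t_y(\phi+\psi)<\infty$, a contradiction.

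The sets $\{c_k\ge c+2\}$ are constructible, increase with $k$, and cover $B\times X$. So one of them is all of $B\times X$. Fix this $k$.

For $m\gg0$, global maps surject onto the $k$-jets at any point and onto the $1$-jets at any $c$ distinct points. Hence the maps with $t_y\ge k$ for some $y$ have codimension at least $c$.

At a point where $E_b$ is locally free, singularity of $\det\phi$ imposes at least three conditions on the $1$-jet. So the maps singular at $c$ such points have codimension at least $3c-2c=c$.

For all other maps, $\sum t_y\le k(c+\#\operatorname{Sing}E_b)$, which is bounded. $\square$

### The induction

Assume Theorem A in degrees $<j$, and fix $\lambda$ as in Theorem 5.1. By (2.1), it suffices to treat $H^j(\mathcal M_n)$. Let $\iota:\operatorname{Quot}_n\to\mathcal M_n$ be the natural map. By Corollary 7.2, for $n\gg0$ the map $\iota^*$ is bijective in degrees $<j$, and
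$$H^j(\mathcal M_n)=R^j\oplus N_n,\qquad N_n=\ker\iota^* .$$
We must prove that $N_n=0$ for $n\gg0$.

*Step 1. The spaces $N_n$ stabilize.*

Let $\xi\in N_n$. By Proposition 6.2(1), its pullback to $T_n$ is $p^*\eta$ for a unique $\eta\in H^j(\mathcal M_{n-1}\times\mathcal S)$. This pullback vanishes on the nested Quot scheme. Proposition 6.2(1) for Quot schemes gives $(\iota\times1)^*\eta=0$. Since $\iota^*$ is injective in lower degrees, $\eta\in N_{n-1}$.

By Theorem 5.1, the resulting map $N_n\to N_{n-1}$ is injective. These spaces are finite-dimensional, so it is bijective for $n\gg0$.

Fix $n$ in this range and $\xi_n\in N_n$. Let $\xi_{n'}\in N_{n'}$, for $n'\ge n$, be the corresponding classes. For every family of inclusions $\mathcal E'\subset\mathcal E$ of colength $n'-n$ over a projective base, with $\mathcal E$ a family in $\mathcal M_n$, we have
$$\xi_{n'}(\mathcal E')=\xi_n(\mathcal E).\tag{8.1}$$
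Indeed, this holds by construction on the projective scheme of composition series of $\mathcal E/\mathcal E'$. It descends by (T2), applied to the pure Hodge structure $H^j(\mathcal M_n)\oplus H^j(\mathcal M_{n'})$.

*Step 2. A family that detects $\xi_n$.*

Take $\widetilde Y$ and its family $\mathcal E$ as in §4, so that $H^j(\mathcal M_n)\to H^j(\widetilde Y)$ is injective. Put $G=E_0(-m)$ with $m\gg0$. Let $\Pi\to\widetilde Y$ be the projective bundle of lines in $\operatorname{Hom}(G,E_y)$. Let $\Lambda\subset|rmH|$ be the open set of integral curves.

By Lemma 8.1, the complement of $\Lambda$ and the locus in $\Pi$ where $\det\phi\notin\Lambda$ both have codimension at least $j+2$. A general linear section $B\subset\Pi$ of dimension $j+1$ avoids the second locus. Thus $B$ is projective, $H^j(\Pi)\to H^j(B)$ is injective, and the determinant gives a morphism
$$B\to\Lambda,\qquad b\mapsto\Gamma_b .$$
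For $b\in B$, the quotient $F_b=E_b/G$ has no subsheaf of finite positive length, because $G$ is locally free and $E_b$ is torsion-free. So $F_b$ is torsion-free of rank one on $\Gamma_b$, and $G\subset E_b\subset G(\Gamma_b)$.

*Step 3. The class $\xi_n(\mathcal E)|_B$ is pulled back from $\Lambda$.*

For $n'\gg0$, let $P\to\Lambda$ be the relative Quot scheme of sheaves $E'$ such that
$$G\subset E'\subset G(\Gamma),\qquad E'/G\text{ has rank one on }\Gamma,\qquad c_2(E')=c_2(E_0)+n' .$$
This map is projective. It is surjective because, by Riemann–Roch, every line bundle of sufficiently negative degree embeds in $G(\Gamma)|_\Gamma$. In the twisted case, the possible degrees form a coset of $\mathbb Z$ that depends only on the homology class of $\Gamma$.

All these $E'$ lie in $\mathcal M_{n'}^{\lambda'}$ for some $\lambda'\ge\lambda$ independent of $n'$. By (2.1), $\xi_{n'}$ extends to that stack once $n'$ is large. It therefore defines a class $\xi_{n'}(\mathcal E')\in H^j(P)$.

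Put $P_B=B\times_\Lambda P$, and let $P'\subset P_B$ be the closed set where $E'\subset E_b$. Let $J$ be the moduli space of stable one-dimensional sheaves on $X$ with the invariants of $F'=E'/G$. Consider the proper map
$$P_B\to B\times J,\qquad (b,E')\mapsto(b,F').$$
Each nonempty fibre is a projective space $\mathbb P\operatorname{Hom}(F',G(\Gamma_b)|_{\Gamma_b})$. The set $P'$ meets it in the linear subspace $\mathbb P\operatorname{Hom}(F',F_b)$.

These subspaces are large. The sheaf $F_b$ contains a line bundle $L$ of degree $\chi(F_b)-1$. Duality on the Gorenstein curve $\Gamma_b$ gives
$$\dim\operatorname{Hom}(F',F_b)\ge\dim\operatorname{Hom}(F',L)\ge n'-n-2p_a(\Gamma_b)+1 .$$
By proper base change, $H^j(P_B)\to H^j(P')$ is therefore bijective for $n'\gg0$. Equation (8.1) holds on $P'$, so it holds on $P_B$.

By (T3) there is a retraction $H^j(P)\to H^j(\Lambda)$. Base change gives a compatible retraction $H^j(P_B)\to H^j(B)$. Applying it to (8.1) proves Step 3.

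*Step 4. Conclusion.*

The complement of $\Lambda$ has high codimension. So $H^j(\Lambda)$ is zero for odd $j$, and is spanned by a power of the hyperplane class for even $j$. For odd $j$ we get $\xi_n=0$ at once.

Let $j$ be even. The hyperplane class pulls back to the restriction of a class $\zeta\in H^2(\Pi)$ that has degree $r$ on the fibres of $\Pi\to\widetilde Y$. By Steps 2 and 3,
$$\xi_n(\mathcal E)=c\,\zeta^{j/2}\quad\text{in }H^j(\Pi)$$
for some $c\in\mathbb Q$. If $j>0$, restriction to a fibre gives $c=0$, so $\xi_n=0$. If $j=0$, then $\xi_n$ is constant and lies in $N_n$, so again $\xi_n=0$.

Thus $N_n=0$. Together with (2.1) and Corollary 4.2, this proves Theorem A. $\square$

*Proof of Corollary B.* Tensor product gives an étale Galois cover $M_n^s\times\operatorname{Pic}^0(X)\to\widetilde M_n^s$ with group $\operatorname{Pic}^0(X)[r]$. This group fixes the tautological classes and acts trivially on $H^*(\operatorname{Pic}^0(X))$. In the stable range we therefore have
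$$H^*(\widetilde M^s_n)=R\otimes H^*(\operatorname{Pic}^0(X)).$$
This respects Hodge structures when the generators indexed by $(k,a)$ carry the structure $H_a(X)(-k)$. Counting generators gives the stated series. By [Gö, GS], the same count gives the limiting Betti and Hodge numbers of $\operatorname{Pic}^0(X)\times X^{[n]}$. $\square$

## 9. Proof of Theorem C

Newton's identities are triangular, so we may use the classes $c_k(\mathcal E)/\gamma$ as free generators of $R$. Write $R=R'\otimes R''$, where $R'$ is generated by those with $k\le r$ and $R''$ by those with $k>r$. The ideal $I=R'\otimes R''^{>0}$ restricts to zero on the stack $\mathcal M_{n,0}$ of vector bundles. By (2.1), we must show that $H^j(\mathcal M_{n,0})=R^j/I^j$ for $n\gg0$. Assume this in degrees $<j$.

For locally closed $Z\subset\mathcal M_n$, put $\mathsf h^i(Z)=H^{BM}_{2d_n-i}(Z)$. If $Z$ is open, $i$ is fixed and $n\gg0$, then $\mathsf h^i(Z)=H^i(Z)$. This follows from Proposition 4.1, (T1) and Poincaré duality on the smooth locus. With $\partial=\mathcal M_n\setminus\mathcal M_{n,0}$, Theorem A gives an exact sequence
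$$\mathsf h^j(\partial)\to R^j\to H^j(\mathcal M_{n,0})\to\mathsf h^{j+1}(\partial)\to R^{j+1}.\tag{9.1}$$

We bound $\mathsf h^i(\partial)$ using the strata $\mathcal M_{n,\ell}$ with $\ell\ge1$. They have dimension at most $d_n-(r-1)\ell+O(1)$. So only boundedly many $\ell$ contribute in a given degree.

Give an element of $\mathsf K_\ell$ of degree $e$ the *codegree* $4r\ell-e$. A generator indexed by $(k,a)$ has codegree $2k'-a$, where $k'=2rm_k-k$. The map $k\mapsto k'$ sends $rm-i$ to $rm+i$ for $m\ge1$ and $1\le i\le r$. It is therefore a bijection from $\{k\ge0\}$ to $\{k'>r\}$.

Consequently $\mathsf K$, graded by codegree, has the same Poincaré series as $R''$. The part $\bigoplus_{\ell\ge1}\mathsf K_\ell$ corresponds to $R''^{>0}$, and it lies in codegrees at least $2r-2\ge2$.

Apply Proposition 7.1 to the maps $\mathcal M_{n,\ell}\to\mathcal M_{n-\ell,0}$ of (S4). For $i\le j+1$, only the cohomology of $\mathcal M_{n-\ell,0}$ in degrees $<j$ enters. The induction hypothesis gives
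$$\dim\mathsf h^i(\partial)\le\dim\,(R'\otimes R''^{>0})^i=\dim I^i\qquad(i\le j+1).$$

On the other hand, the image of $\mathsf h^i(\partial)\to R^i$ is the kernel of restriction to $\mathcal M_{n,0}$, so it contains $I^i$. For $i=j$ and $i=j+1$, this map is therefore injective with image $I^i$. Now (9.1) gives $H^j(\mathcal M_{n,0})=R^j/I^j$. $\square$

## References

- [AB] M. Atiyah, R. Bott, *The Yang–Mills equations over Riemann surfaces*, Phil. Trans. Roy. Soc. A 308 (1983).
- [AJ] M. Atiyah, J. Jones, *Topological aspects of Yang–Mills theory*, Comm. Math. Phys. 61 (1978).
- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [BHMM] C. Boyer, J. Hurtubise, B. Mann, R. J. Milgram, *The topology of instanton moduli spaces I*, Ann. of Math. 137 (1993).
- [CW] I. Coskun, M. Woolf, *The stable cohomology of moduli spaces of sheaves on surfaces*, J. Differential Geom. 121 (2022).
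- [De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).
- [DK] S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.
- [FL] W. Fulton, R. Lazarsfeld, *On the connectedness of degeneracy loci and special divisors*, Acta Math. 146 (1981).
- [Ga] E. Gasparim, *The Atiyah–Jones conjecture for rational surfaces*, arXiv:math/0403138.
- [GL] D. Gieseker, J. Li, *Moduli of high rank vector bundles over surfaces*, J. Amer. Math. Soc. 9 (1996).
- [GM] M. Goresky, R. MacPherson, *Stratified Morse Theory*, Springer, 1988.
- [Gö] L. Göttsche, *The Betti numbers of the Hilbert scheme of points on a smooth projective surface*, Math. Ann. 286 (1990).
- [GS] L. Göttsche, W. Soergel, *Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces*, Math. Ann. 296 (1993).
- [HL] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge, 2010.
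- [HM] J. Hurtubise, R. J. Milgram, *The Atiyah–Jones conjecture for ruled surfaces*, J. Reine Angew. Math. 466 (1995).
- [HR] N. Hoffmann, F. Reede, *Torsion-free rank one sheaves over del Pezzo orders*, arXiv:1603.03324.
- [HS] N. Hoffmann, U. Stuhler, *Moduli schemes of generically simple Azumaya modules*, Doc. Math. 10 (2005).
- [JL] Q. Jiang, N. C. Leung, *Derived category of projectivizations and flops*, Adv. Math. 396 (2022).
- [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- [Lb] M. Lieblich, *Moduli of twisted sheaves*, Duke Math. J. 138 (2007).
- [Li1] J. Li, *Algebraic geometric interpretation of Donaldson's polynomial invariants*, J. Differential Geom. 37 (1993).
- [Li2] J. Li, *The first two Betti numbers of the moduli spaces of vector bundles on surfaces*, arXiv:alg-geom/9504010.
- [Ma] S. Mandal, *On the stabilization of the Betti numbers of the moduli space of sheaves on $\mathbb P^2$*, arXiv:1908.09977.
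- [Mk] E. Markman, *Integral generators for the cohomology ring of moduli spaces of sheaves over Poisson surfaces*, Adv. Math. 208 (2007).
- [Mo] S. Mozgovoy, *Motivic classes of Quot-schemes on surfaces*, arXiv:1911.07561.
- [MS] S. Mukai, F. Sakai, *Maximal subbundles of vector bundles on a curve*, Manuscripta Math. 52 (1985).
- [NY] H. Nakajima, K. Yoshioka, *Lectures on instanton counting*, CRM Proc. Lecture Notes 38 (2004).
- [OG] K. O'Grady, *Moduli of vector bundles on projective surfaces: some basic results*, Invent. Math. 123 (1996).
- [Pi] A. Piskunov, *Topology and geometry of moduli spaces of semistable sheaves on bielliptic surfaces*, arXiv:2607.18918.
- [Si] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety I*, Publ. Math. IHÉS 79 (1994).
- [Ta] C. Taubes, *The stable topology of self-dual moduli spaces*, J. Differential Geom. 29 (1989).
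- [Y1] K. Yoshioka, *Moduli spaces of stable sheaves on abelian surfaces*, Math. Ann. 321 (2001).
- [Y2] K. Yoshioka, *Moduli spaces of twisted sheaves on a projective variety*, Adv. Stud. Pure Math. 45 (2006).
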